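\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\cK}{\mathcal K}
\newcommand{\om}{\omega}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar\partial}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\ddc}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\ip}[2]{\langle\nabla #1,\nabla #2\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\PSH}{PSH}
\DeclareMathOperator{\re}{Re}
\allowdisplaybreaks

\title[Singular K\"ahler metrics of bounded scalar curvature]{Strict positivity and metric completion for singular K\"ahler metrics of bounded scalar curvature}
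\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study singular K\"ahler metrics on a compact K\"ahler space with klt singularities, with bounded potential and with volume form comparable to an adapted measure. If such a metric has bounded scalar curvature on the regular locus, then it dominates a smooth K\"ahler metric, its Ricci potential is Lipschitz, and its metric completion is homeomorphic to the underlying complex space. In particular this holds for singular metrics of constant scalar curvature. No lower bound on the Ricci curvature is assumed, and the space need not be projective or smoothable, or admit a special resolution.
\end{abstract}
\maketitle

\section{Introduction}

Let $(X,\theta)$ be a compact connected normal K\"ahler space of dimension $n\ge2$ with klt singularities, and let $M=X^{\rm reg}$. We consider the scalar curvature equation for $\om=\theta+\ddc\ph$ on $M$, written as the system
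\begin{equation}\label{system}
\om^n=e^F\Omega,\qquad \Delta_\om F=-S+\tr_\om\eta .
\end{equation}
Here $S$ is the scalar curvature, $\Omega$ is an adapted volume measure and $\eta=\Ric(\Omega)$. Thus $\Omega$ is locally a smooth positive multiple of $(\sigma\wedge\bar\sigma)^{1/r}$, where $\sigma$ generates $rK_X$. Smooth functions and smooth K\"ahler metrics on $X$ are understood through local embeddings in $\C^N$. In particular $-C\theta\le\eta\le C\theta$.

When $X$ is smooth and $S$ is constant, Chen and Cheng \cite{CC} showed that an entropy bound controls $\ph$ and $F$ in $L^\infty$, and then all derivatives of $\om$. Existence results for singular solutions were obtained by Pan--T\^o--Trusiani \cite{PTT} on smoothable varieties, and by Pan--T\^o \cite{PT} and Boucksom--Jonsson--Trusiani \cite{BJT} on spaces with a suitable resolution. We work in the class defined by the two zeroth order bounds. Let $\cK$ be the set of currents $\om=\theta+\ddc\ph$ which are smooth K\"ahler metrics on $M$ and satisfy
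$$
\ph\in\PSH(X,\theta)\cap L^\infty(X),\qquad F=\log\frac{\om^n}{\Omega}\in L^\infty(M).
$$
By a \emph{singular cscK metric} we mean an element of $\cK$ with constant scalar curvature on $M$. No condition is imposed on the derivatives of $\ph$ or $F$ near the singular set.

There are two basic questions about the geometry of such a metric. Is it a \emph{K\"ahler current}, that is, is $\om\ge c\theta$ for some $c>0$? Does the metric completion of $(M,d_\om)$ recover $X$?

For K\"ahler--Einstein metrics, strict positivity was proved by Guedj--Guenancia--Zeriahi \cite{GGZ} in several cases and by Chen--Chiu--Hallgren--Sz\'ekelyhidi--T\^o--Tosatti \cite{CCH} in general. The completion has been identified with $X$ in a number of settings, for example by Donaldson--Sun \cite{DS}, Song \cite{So} and Sz\'ekelyhidi \cite{Sz}. These results use a lower bound for the Ricci curvature, which a scalar curvature equation does not provide. We answer both questions for cscK metrics.

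\begin{theorem}\label{thm:csck}
Let $\om$ be a singular cscK metric on a compact klt K\"ahler space $(X,\theta)$. Then $\om\ge c\theta$ for some $c>0$, and the identity of $M$ extends to a homeomorphism from $X$ onto the metric completion of $(M,d_\om)$.
\end{theorem}

Constancy of the scalar curvature plays no role. The main estimate is the following.

\begin{theorem}\label{thm:main}
Let $\om\in\cK$ have bounded scalar curvature on $M$. Then there is $C>0$ such that
$$
\theta\le C\om,\qquad |\nabla\ph|_\om+|\nabla F|_\om\le C,\qquad \int_M|\Ric(\om)|_\om^2\,\om^n\le C .
$$
\end{theorem}

The second order estimate of \cite{CC} uses a lower bound for the bisectional curvature of $\theta$, which generally fails on a singular space. We replace it by an integral form of the Chern--Lu inequality. The more serious difficulty is that $(M,\om)$ is incomplete, so the integrations by parts have to be justified. For $\tr_\om\theta$ we do this with an approximation of $\om$ along which the energy of $F$ does not concentrate. For $|\nabla F|$ we estimate the two halves of the Hessian by two different approximations on complete K\"ahler metrics.

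We turn next to distances. Guo, Song and Sturm \cite{GSS}, extending a theorem of Y.~Li \cite{Li} to normal spaces, identify the completion with $X$ for K\"ahler currents with H\"older continuous potentials. We use their method of pushing the metric forward by a finite projection. In the class $\cK$, boundedness of the potential is enough.

\begin{theorem}\label{thm:distance}
Let $\om\in\cK$ satisfy $\om\ge c\theta$ for some $c>0$. Then the identity of $M$ extends to a homeomorphism from $X$ onto the metric completion of $(M,d_\om)$.
\end{theorem}

\noindent\textit{Remark:} The two-sided bound on $F$ is used throughout. We do not treat solutions of \eqref{system} for which only $e^F\in L^p$ is known.

\medskip
Section 2 contains the cutoff, Hardy and Sobolev estimates. In Section 3 we show that $\tr_\om\theta$ lies in every $L^p$. Theorem \ref{thm:main} is proved in Section 4 and Theorem \ref{thm:distance} in Section 5. Section 6 deduces Theorem \ref{thm:csck} and a H\"older comparison of distances.

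\section{Analysis on the regular locus}

Unless otherwise indicated, norms refer to $\om$, and integrals are taken over $M$ against $\om^n$. In a unitary frame we write
$$
\Delta u=u_{i\bar i},\qquad \ip uv=\re(u_iv_{\bar i}),\qquad T=\tr_\om\theta=n-\Delta\ph
$$
for real functions $u,v$. The space $W^{1,2}$ consists of the functions in $L^2$ whose weak gradient on $M$ is in $L^2$.

Fix a log resolution $\tilde X\to X$ of the ideal of $X^{\rm sing}$ which is an isomorphism over $M$, and let $E$ be the divisor of the pulled back ideal. We suppress pullbacks from the notation. Fix a K\"ahler form $\beta$ on $\tilde X$ with $\beta=\theta+\ddc\psi$ on $M$, where $\psi$ is smooth on $M$ and has logarithmic poles along $E$. The klt condition means that $\Omega/\beta^n\in L^p(\beta^n)$ for some $p>1$.

By \cite[Lemma 5]{De} there is a function $\Psi\le-1$ with $\ddc\Psi\ge-A\theta$, of the form
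$$
\Psi=\log\sum_\nu\rho_\nu^2\sum_a|f_{\nu,a}|^2 ,
$$
where the $\rho_\nu$ are smooth cutoff functions and the $f_{\nu,a}$ are local generators of the ideal of $X^{\rm sing}$. It is smooth on $M$ and tends to $-\infty$ along $X^{\rm sing}$. Since $e^{\Psi/2}$ is Lipschitz for $\theta$,
\begin{equation}\label{gradPsi}
|\nabla\Psi|^2\le Ce^{-\Psi}T .
\end{equation}
Let $\chi$ be a smooth function with values in $[0,1]$, equal to $1$ on $[-1,0]$ and to $0$ on $(-\infty,-2]$. Put $\chi_s=\chi(\Psi/s)\in C_c^\infty(M)$.

The next two lemmas hold for any $\om=\theta+\ddc\ph$ with bounded potential which is smooth and K\"ahler on $M$.

\begin{lemma}\label{lem:cutoff}
We have $\int(1+T)|\Psi|<\infty$ and $\int|\nabla\Psi|^2<\infty$. Hence
\begin{equation}\label{cut}
\int|\nabla\chi_s|^2=o(s^{-2})\quad\text{as }s\to\infty,
\end{equation}
and $C_c^\infty(M)$ is dense in $W^{1,2}$. If moreover $T\in L^2$, then
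\begin{equation}\label{logcut}
\lim_{s\to\infty}\int|\nabla\chi_s|^2\log^2(2+|g|)=0\quad\text{for every }g\in L^2 .
\end{equation}
\end{lemma}

\begin{proof}
On $\tilde X$ we have $\ddc\Psi=2\pi[E]+\gamma$ with $\gamma$ smooth and closed. The Chern--Levine--Nirenberg inequality shows that $\Psi$ is integrable for $\om^n$ and for $\beta\wedge\om^{n-1}$. Thus $\int|\Psi|(1+T+|\Delta\Psi|)<\infty$. As $X^{\rm sing}$ has codimension at least two,
$$
\int\Delta\Psi=n\int_{\tilde X}\gamma\wedge\om^{n-1}=-2\pi n\,E\cdot[\theta]^{n-1}=0 .
$$
For an integer $k\ge0$, let $\kappa$ be the $C^{1,1}$ function with $\kappa'=0$ below $-k-1$, $\kappa''=1$ on $(-k-1,-k)$, and $\kappa'=1$ above $-k$. Since $\kappa(\Psi)$ is constant near $X^{\rm sing}$, we have $\int\Delta\kappa(\Psi)=0$. Therefore
$$
\int_{\{-k-1<\Psi<-k\}}|\nabla\Psi|^2=\int(1-\kappa'(\Psi))\Delta\Psi\le\int_{\{\Psi<-k\}}|\Delta\Psi| .
$$
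Summing over $k$ gives $\nabla\Psi\in L^2$, and \eqref{cut} follows. For density, truncate a given function and multiply it by $\chi_s$.

In \eqref{logcut}, the set where $\log(2+|g|)\le5s$ contributes $o(1)$ by \eqref{cut}. On its complement we have $\log^4(2+|g|)\le Ce^{-5s}(2+|g|)^2$, while $|\nabla\chi_s|^2\le Ce^{2s}T$ by \eqref{gradPsi}. The Cauchy--Schwarz inequality bounds that contribution by $Ce^{-s/2}$.
\end{proof}

We shall repeatedly use the following consequence. Suppose that an inequality
$$
\int\big(V\cdot\nabla\zeta+h\zeta\big)\le0,\qquad V\in L^2,\quad h\in L^1,
$$
holds for nonnegative $\zeta\in C_c^\infty(M)$. Testing it with $\chi_s\zeta$ shows that it holds for all bounded nonnegative $\zeta\in W^{1,2}$.

\begin{lemma}\label{lem:hardy}
If $v$ is smooth and bounded on $M$ and $\Delta v\ge-C$, then
\begin{equation}\label{hardy}
\int\big(|\nabla v|^2+|\Delta v|\big)g^2\le C'\|g\|_{W^{1,2}}^2\qquad\text{for all }g\in W^{1,2}.
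\end{equation}
This applies in particular to $v=-\ph$, and so $\int Tg^2\le C'\|g\|_{W^{1,2}}^2$.
\end{lemma}

\begin{proof}
Let $g\in C_c^\infty(M)$. Multiplying $\Delta e^v\ge e^v(|\nabla v|^2-C)$ by $g^2$ and integrating by parts bounds $\int|\nabla v|^2g^2$. Then use $|\Delta v|\le\Delta v+2C$ and integrate by parts again. The general case follows by density and Fatou's lemma.
\end{proof}

\begin{lemma}\label{lem:sobolev}
For $\om\in\cK$ there are $q>1$ and $C>0$ such that $\|g\|_{L^{2q}}\le C\|g\|_{W^{1,2}}$. Consequently $(M,d_\om)$ has finite diameter, and
\begin{equation}\label{noncollapse}
\int_{B_\om(x,r)}\om^n\ge C^{-1}r^{2q/(q-1)},\qquad x\in M,\quad 0<r\le1 .
\end{equation}
\end{lemma}

\begin{proof}
By Yau's theorem there are K\"ahler metrics $\om_j\in[\theta+j^{-1}\beta]$ on $\tilde X$ such that $\om_j^n/\beta^n\to\om^n/\beta^n$ in $L^p(\beta^n)$, for some $p>1$. Guo, Phong, Song and Sturm \cite{GPSS1,GPSS2} prove that the Sobolev inequality holds with uniform $q$ and $C$ for K\"ahler metrics on a fixed compact manifold whose classes are bounded, whose volumes are bounded below, and whose densities are bounded in $L^p$. This applies to the $\om_j$.

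Put $A_j=\om^{-1}\om_j$ on $M$. Then $\det A_j\to1$ in $L^1$, and the nonnegative function $\tr A_j-n(\det A_j)^{1/n}$ has integral tending to zero. So, along a subsequence, $\om_j\to\om$ almost everywhere. The measures $\theta\wedge\om_j^{n-1}$ converge in $L^1$, since their masses converge. For $g\in C_c^\infty(M)$ we have $\ii\,\partial g\wedge\db g\le C_g\theta$, so the Sobolev inequality for $g$ passes to the limit. It extends to $W^{1,2}$ by density.

Let $V(r)$ be the left side of \eqref{noncollapse}. Taking $g=(r-d_\om(x,\cdot))_+$ gives $rV(r/2)^{1/(2q)}\le CV(r)^{1/2}$. Iterating this, and using that $x$ is a smooth point, gives \eqref{noncollapse}. The diameter is finite because the total volume is finite.
\end{proof}

\section{Integrability of the trace}

From now until the end of Section 4, $\om\in\cK$ has bounded scalar curvature. Choose $m>0$ with $\eta+m\theta\ge\theta$ and set
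$$
G=F-m\ph,\qquad w=\log(1+T).
$$
The function $G$ is bounded, and \eqref{system} gives
\begin{equation}\label{G}
\Ric(\om)+\ddc G\ge\theta-m\om,\qquad T-C\le\Delta G\le C(1+T).
\end{equation}
In particular Lemma \ref{lem:hardy} applies to $G$. It follows that
\begin{equation}\label{hardy2}
\int\big(|\nabla F|^2+|\nabla G|^2+T\big)g^2\le C\|g\|^2_{W^{1,2}} .
\end{equation}

\begin{proposition}\label{prop:Lp}
$T\in L^p$ for every $p<\infty$.
\end{proposition}

\subsection{The Chern--Lu inequality in divergence form}
The following lemma is local and applies to any K\"ahler metric $\om$ on $M$. Let $P=\theta/(1+T)$, so that $0\le P\le\om$, and put $P(u,v)=\re(u_{\bar j}P_{j\bar i}v_i)$. This is a symmetric bilinear form with $0\le P(u,u)\le|\nabla u|^2$.

\begin{lemma}\label{lem:CL}
Suppose that $\Ric(\om)+\ddc v\ge-K(\om+\theta)$ for a smooth function $v$. Then for nonnegative $\zeta\in C_c^\infty(M)$,
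\begin{align}
\int\Big(\ip w\zeta+P(v,\zeta)+\zeta\ip vw-\zeta P(v,w)\Big)&\le C\int(1+T)\zeta,\label{CL1}\\
\int\ip w\zeta-\int P(-v,\zeta)&\le\int\zeta\big(|\nabla v|^2+C(1+T)\big),\label{CL2}
\end{align}
where $C$ depends only on $K$ and $(X,\theta)$.
\end{lemma}

\begin{proof}
Locally $\theta$ is the pullback of an ambient K\"ahler metric of bounded curvature by a holomorphic map $f$. The Chern--Lu inequality reads
$$
\Delta T\ge|\nabla\partial f|^2+R_{i\bar j}\theta_{j\bar i}-CT^2 .
$$
Set $D_{ik}=f_{ik}-f_iw_k$. Since $T_k=\langle f_{ik},f_i\rangle=(1+T)w_k$,
$$
|D|^2\le|\nabla\partial f|^2-(1+T)|\nabla w|^2 .
$$
Let $Z_j=\nabla_iP_{j\bar i}$. On the one hand $Z_j=\langle D_{ji},f_i\rangle/(1+T)$, so $|Z|^2\le|D|^2/(1+T)$. On the other hand $\theta$ is closed, so $Z_j=w_j-P_{j\bar i}w_i$. We obtain
$$
\Delta w\ge|Z|^2-v_{i\bar j}P_{j\bar i}-C(1+T).
$$
Multiply by $\zeta$ and integrate by parts:
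$$
\int\Big(\ip w\zeta+P(v,\zeta)+\zeta\re(v_{\bar j}Z_j)+\zeta|Z|^2\Big)\le C\int(1+T)\zeta .
$$
Dropping $|Z|^2$ gives \eqref{CL1}. Using $\re(v_{\bar j}Z_j)+|Z|^2\ge-|\nabla v|^2$ gives \eqref{CL2}.
\end{proof}

\subsection{An approximation with convergent energy}
We cannot yet remove the support condition on $\zeta$, because we do not know that $w\in W^{1,2}$. We therefore approximate $\om$ by one step of a twisted Ricci iteration, as in Rubinstein \cite{Ru} and Berman \cite{Be}. For $0<t<1$ consider
\begin{equation}\label{iter}
\om_t^n=e^{F_t}\Omega,\qquad \om_t=\theta+\ddc\ph_t,\qquad F_t=\frac{\ph_t-\ph}{t}.
\end{equation}
A subscript $t$ will indicate quantities defined by $\om_t$.

\begin{lemma}\label{lem:iter}
Equation \eqref{iter} has a solution $\om_t\in\cK$. It satisfies $\inf F\le F_t\le\sup F$ and $w_t\in W^{1,2}(\om_t)$.
\end{lemma}

\begin{proof}
Here $t$ is fixed and constants may depend on it. Write $\Omega=e^{\psi^+-\psi^-}\beta^n$, where $\psi^\pm$ are quasi-psh with logarithmic poles along $E$. Choose smooth $\psi_j^\pm\downarrow\psi^\pm$ with $\ddc\psi^\pm_j\ge-C\beta$. By Demailly's regularization, choose smooth $\ph^j\downarrow\ph$ which are psh for $\theta_j=\theta+j^{-1}\beta$. Solve on $\tilde X$
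$$
\alpha_j^n=e^{(u_j-\ph^j)/t+\psi_j^+-\psi_j^-}\beta^n,\qquad \alpha_j=\theta_j+\ddc u_j .
$$
The $u_j$ are uniformly bounded \cite{EGZ}. We have
$$
\Ric(\alpha_j)\ge-C\beta-t^{-1}\alpha_j-(C\beta+\ddc\psi_j^+),
$$
and the form in parentheses is nonnegative. Hence the Chern--Lu inequality gives
$$
\Delta_{\alpha_j}\big(\log\tr_{\alpha_j}\beta+\psi_j^+\big)\ge-C\tr_{\alpha_j}\beta-C .
$$
Also $\Delta_{\alpha_j}(u_j-\psi)\le n-\tr_{\alpha_j}\beta$ on $M$. The maximum principle for $\log\tr_{\alpha_j}\beta+\psi_j^+-C'(u_j-\psi)$, with $C'$ large, yields
\begin{equation}\label{tsuji}
\log\tr_{\alpha_j}\beta\le C|\Psi| .
\end{equation}
With the volume bound, this makes $\alpha_j$ uniformly equivalent to $\beta$ on compact subsets of $M$. A subsequential limit $\ph_t$ of the $u_j$ is a bounded solution of \eqref{iter} with locally bounded Laplacian on $M$. It is smooth there by \cite{Wa} and Schauder estimates. The functions $\ph+t\inf F$ and $\ph+t\sup F$ are a subsolution and a supersolution of \eqref{iter}, so the comparison principle gives the bounds on $F_t$.

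By \eqref{tsuji} we have $w_t\le C|\Psi|$. Moreover $\Ric(\om_t)=\eta+(\om-\om_t)/t\ge-C(\om_t+\theta)$. Apply \eqref{CL2} to $\om_t$ with $v=0$ and $\zeta=\chi_s^2w_t$. Since $w_t|\nabla\chi_s|_t\le C|\nabla\Psi|_t$, we get
$$
\int\chi_s^2|\nabla w_t|_t^2\,\om_t^n\le C\int\big(|\nabla\Psi|_t^2+(1+T_t)|\Psi|\big)\om_t^n .
$$
The right side is finite by Lemma \ref{lem:cutoff}.
\end{proof}

\begin{lemma}\label{lem:energy}
Let $A_t=\om^{-1}\om_t$. Along a sequence $t\to0$, we have $A_t\to I$ almost everywhere and in $L^1$, and
$$
|\nabla F_t|_t^2\,\om_t^n\to|\nabla F|^2\om^n,\qquad T_t\,\om_t^n\to T\om^n\qquad\text{in }L^1 .
$$
\end{lemma}

\begin{proof}
For $0\le j\le n-1$ set
$$
J_j(t)=\int e^{-F_t}\,\ii\,\partial F_t\wedge\db F_t\wedge\om_t^j\wedge\om^{n-1-j}.
$$
Lemmas \ref{lem:cutoff} and \ref{lem:hardy}, applied to the metric $(\om+\om_t)/2$, show that these integrals are finite and that we may integrate by parts. Since $\om_t-\om=t\ddc F_t$,
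$$
t\sum_jJ_j(t)=\int e^{-F_t}(\om_t^n-\om^n)=\int\Big(1-\frac1{\det A_t}\Big)\Omega .
$$
Next, $\tr A_t-n=t\Delta F_t$ and $\Omega=e^{-F}\om^n$. Since $F\in W^{1,2}$ by \eqref{hardy2},
$$
\int(\tr A_t-n)\,\Omega=t\int\ip{F_t}F\,\Omega .
$$
Combining these identities,
\begin{equation}\label{key}
\sum_jJ_j(t)+\frac1t\int\Big(\tr A_t+\frac1{\det A_t}-n-1\Big)\Omega=\int\ip{F_t}F\,\Omega .
\end{equation}
By the arithmetic--geometric mean inequality, the expression in parentheses is nonnegative and vanishes only at $A_t=I$. It is also a proper function of $A_t$, and is at least $\tr A_t-n-1$.

Now $J_0(t)\ge c\|\nabla F_t\|_{L^2}^2$, with $c$ independent of $t$. So $\nabla F_t$ is bounded in $L^2$ and both sides of \eqref{key} are bounded. It follows that $A_t\to I$ in $L^1$, and almost everywhere along a sequence. Hence $F_t=F+\log\det A_t\to F$ almost everywhere, and $\nabla F_t\to\nabla F$ weakly in $L^2$.

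The right side of \eqref{key} thus tends to $J=\int|\nabla F|^2\Omega$. By Egorov's theorem and weak lower semicontinuity, $\liminf J_j(t)\ge J/n$ for every $j$. Therefore $J_j(t)\to J/n$ for every $j$.

For $j=0$ this says that $\nabla F_t\to\nabla F$ strongly in $L^2$, so we may assume convergence almost everywhere. For $j=n-1$ it says that $\int|\nabla F_t|^2_t\,\Omega\to J$. Nonnegative functions which converge almost everywhere, and whose integrals converge to the integral of the limit, converge in $L^1$. This gives the first limit, as $F_t\to F$ boundedly. The second follows in the same way, because $\int T_t\,\om_t^n=n[\theta]^n$.
\end{proof}

\begin{lemma}\label{lem:start}
There is $p_0\in(0,1)$ such that $e^{p_0w/2}\in W^{1,2}$. Consequently
\begin{equation}\label{dom}
e^{p_0w}\big(|\nabla w|^2+|\nabla G|^2+1+T\big)\in L^1 .
\end{equation}
\end{lemma}

\begin{proof}
We have $\Ric(\om_t)+\ddc F_t=\eta\ge-C\theta$. So \eqref{CL2} holds for $\om_t$ and $v=F_t$, with a constant independent of $t$. By Lemma \ref{lem:iter} we may take $\zeta=y_t^2$, where
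$$
y_t=\exp\big(\tfrac p2\min(w_t,k)\big),\qquad 0<p<1,\quad k>0.
$$
As $\ip{w_t}\zeta_t=\frac4p|\nabla y_t|_t^2$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{yt}
\int|\nabla y_t|_t^2\,\om_t^n\le Cp\int y_t^2\big(|\nabla F_t|_t^2+1+T_t\big)\om_t^n ,
\end{equation}
with $C$ independent of $t,p,k$.

Let $t\to0$ as in Lemma \ref{lem:energy}. The $y_t$ converge boundedly to $y=\exp(\frac p2\min(w,k))$, and the right side of \eqref{yt} converges. For a smooth compactly supported vector field $V$,
$$
\Big|\int dy_t(V)\,\om^n\Big|\le\|\nabla y_t\|_{L^2(\om_t)}\Big(\int|V|_t^2\,(\det A_t)^{-1}\om^n\Big)^{1/2}.
$$
The last factor tends to $\|V\|_{L^2}$, since $A_t\to I$ in $L^1$ and $\det A_t$ is bounded below. So the left side of \eqref{yt} is lower semicontinuous, and \eqref{yt} holds for $\om$ and $y$. In particular $y\in W^{1,2}$, and \eqref{hardy2} gives
$$
\int|\nabla y|^2\le Cp\,\|y\|^2_{W^{1,2}} .
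$$
Choose $p=p_0$ with $Cp_0\le1/2$. Then $\int|\nabla y|^2\le\int y^2\le\int(1+T)$, and we let $k\to\infty$. Finally \eqref{dom} follows from \eqref{hardy2}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:Lp}}
By Lemma \ref{lem:start}, inequality \eqref{CL1} with $v=G$ holds for bounded nonnegative $\zeta\in W^{1,2}$. By truncation and \eqref{dom}, it then holds for all locally Lipschitz $\zeta\ge0$ such that
\begin{equation}\label{adm}
\zeta\le Ce^{p_0w},\qquad |\nabla\zeta|\le C\zeta\,(|\nabla w|+|\nabla G|).
\end{equation}
The same is true of the identity $\int\ip G\zeta=-\int\zeta\Delta G$.

Take $\zeta=e^{-G}\xi$ in \eqref{CL1}. The two terms containing $\ip Gw$ cancel, and we are left with
$$
\int e^{-G}\Big(\ip w\xi+P(G,\xi)-\xi P(G,G)-\xi P(G,w)\Big)\le C_1\int(1+T)\xi .
$$
Let $W=w+ae^G$, with $a$ to be chosen. Substituting $w=W-ae^G$ gives
\begin{multline}\label{W}
\int e^{-G}\Big(\ip W\xi+P(G,\xi)-\xi P(G,W)+(ae^G-1)\xi P(G,G)\Big)\\
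+a\int\xi\,\Delta G\le C_1\int(1+T)\xi .
\end{multline}
Given $p>1$ and $k>0$, take
$$
\xi=\min\big(e^{pW},\,e^{p_0W+(p-p_0)k}\big).
$$
This satisfies \eqref{adm}, and $\nabla\xi=\kappa\xi\nabla W$ almost everywhere with $\kappa\in\{p_0,p\}$. The large parenthesis in \eqref{W} equals
$$
\xi\Big(\kappa|\nabla W|^2+(\kappa-1)P(G,W)+(ae^G-1)P(G,G)\Big).
$$
It is nonnegative provided that $ae^G-1\ge(\kappa-1)^2/(4\kappa)$ for both values of $\kappa$. Fix such an $a$ with $a\ge C_1+1$. By \eqref{G} we conclude that $\int T\xi\le C_p\int\xi$, with $C_p$ independent of $k$. Splitting the right side according to whether $T\le2C_p$ shows that $\int T\xi$ is bounded independently of $k$. Letting $k\to\infty$ gives $T\in L^{p+1}$.\qed

\section{Proof of Theorem \ref{thm:main}}

We will apply the following gradient estimate to a family of perturbations of $G$.

\begin{proposition}\label{prop:grad}
Let $H$ be a smooth bounded function on $M$ such that
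\begin{equation}\label{H}
\Ric(\om)+\ddc H\ge-K\om,\qquad \Delta H\in L^p\ \text{ for all }p<\infty .
\end{equation}
Then $\ddc H\in L^2$ and $|\nabla H|\in L^\infty$.
\end{proposition}

Since $S$ is bounded, \eqref{H} implies $\Delta H\ge-C$. So Lemma \ref{lem:hardy} applies to $H$, and in particular $H\in W^{1,2}$.

As in \cite{De2}, we approximate $\om$ from above by complete K\"ahler metrics on $M$:
$$
\om_\eps=\om+\eps\big(A\theta-\ddc\log|\Psi|\big)\ \ge\ \om+\eps\,\ii\,\partial\log|\Psi|\wedge\db\log|\Psi| .
$$
They converge smoothly to $\om$ on compact sets as $\eps\to0$.

\subsection{The Hessian}

\begin{lemma}\label{lem:mixed}
$\ddc H\in L^2$.
\end{lemma}

\begin{proof}
For real $h\in C_c^\infty(M)$, let $v_\eps\in W^{1,2}(\om_\eps)$ solve $(\Delta_\eps-1)v_\eps=h$. Then
$$
\|v_\eps\|_{W^{1,2}(\om_\eps)}+\|\Delta_\eps v_\eps\|_{L^2(\om_\eps)}\le C\|h\|_{L^2(\om_\eps)} .
$$
The exact form $n(n-1)(\ddc v_\eps)^2\wedge\om_\eps^{n-2}$ equals $\big((\Delta_\eps v_\eps)^2-|\ddc v_\eps|_\eps^2\big)\om_\eps^n$. Integrating it against squares of cutoff functions with small gradient on the complete manifold $(M,\om_\eps)$ gives $\|\ddc v_\eps\|_{L^2(\om_\eps)}\le C\|h\|_{L^2(\om_\eps)}$.

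A subsequence of the $v_\eps$ converges locally smoothly to a solution $v\in W^{1,2}$ of $(\Delta-1)v=h$ with $\|\ddc v\|_{L^2}\le C\|h\|_{L^2}$. Solutions in $W^{1,2}$ are unique and depend continuously on $h\in L^2$, because $C_c^\infty(M)$ is dense. The estimate therefore extends to all $h\in L^2$. Take $h=\Delta H-H$.
\end{proof}

For the other half of the Hessian we need to know that the two natural domains of $\db$ on functions agree. The proof is a length--area argument.

\begin{lemma}\label{lem:domain}
If $g$ is a smooth complex valued function on $M$ with $g\in L^2$ and $\db g\in L^2$, then $g\in W^{1,2}$.
\end{lemma}

\begin{proof}
For $R\ge1$, consider the following function and smooth real $1$-form on $\C$:
$$
\varrho=\frac1{1+|z|^2/R},\qquad
\lambda=\frac{R\log(1+|z|^2/R)}{|z|^2}\cdot\frac{\ii}2\,(z\,d\bar z-\bar z\,dz).
$$
They satisfy $d\lambda=\varrho\,\ii\,dz\wedge d\bar z$ and $|\lambda|^2\le C_R\,\varrho\log^2(2+|z|)$. By Stokes' theorem,
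$$
\int\chi_s^2\,\varrho(g)\big(|\partial g|^2-|\db g|^2\big)\,\om^n=-2n\int\chi_s\,d\chi_s\wedge g^*\lambda\wedge\om^{n-1}.
$$
The Cauchy--Schwarz inequality gives
$$
\int\chi_s^2\,\varrho(g)|\partial g|^2\le3\int|\db g|^2+C_R\int|\nabla\chi_s|^2\log^2(2+|g|).
$$
Since $T\in L^2$ by Proposition \ref{prop:Lp}, the last term tends to zero by \eqref{logcut}. Let $s\to\infty$ and then $R\to\infty$.
\end{proof}

\begin{lemma}\label{lem:pure}
$H_{ij}+H_iH_j\in L^2$.
\end{lemma}

\begin{proof}
Let $\mu=e^{-H}\om^n$. This measure is comparable to $\om^n$, and
$$
\Ric(\mu)=-\ddc\log\mu=\Ric(\om)+\ddc H\ge-K\om\ge-K\om_\eps ,
$$
where we may assume $K\ge0$. Let $\square=\db^*\db$ on functions, the formal adjoint being taken for the metric $\om$ and the measure $\mu$. Thus $\square g=-\Delta g+H_ig_{\bar i}$. For $u=e^H$ we find $\square u=-u\Delta H$, and hence $f=(\square+1)u\in L^2$.

Define $\square_\eps$ in the same way using $\om_\eps$ and the \emph{same} measure $\mu$. Let $u_\eps$ be the variational solution of $(\square_\eps+1)u_\eps=f$. It is smooth, and
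$$
\int\big(|u_\eps|^2+|\db u_\eps|_\eps^2+|\square_\eps u_\eps|^2\big)d\mu\le C\int|f|^2d\mu .
$$
For compactly supported $(0,1)$-forms $\alpha$, the Bochner--Kodaira identity for $(\om_\eps,\mu)$ is
$$
\|\db\alpha\|^2+\|\db^*\alpha\|^2=\|\nabla^{0,1}\alpha\|^2+\int\Ric(\mu)(\alpha,\alpha)\,d\mu .
$$
Since $\om_\eps$ is complete, we can apply it to cutoffs of $\db u_\eps$ and obtain
$$
\|\nabla^{0,1}\db u_\eps\|^2\le\|\square_\eps u_\eps\|^2+K\|\db u_\eps\|^2\le C .
$$
By interior elliptic estimates, a subsequence converges locally smoothly to a solution $u_0$ of $(\square+1)u_0=f$ such that $u_0$, $\db u_0$ and $\nabla^{0,1}\db u_0$ lie in $L^2$.

By Lemma \ref{lem:domain}, $g=u_0-u$ belongs to $W^{1,2}$, so it is a limit of compactly supported functions. Testing $(\square+1)g=0$ against these gives $g=0$. Therefore $u_{ij}=e^H(H_{ij}+H_iH_j)\in L^2$.
\end{proof}

Now put $v_1=e^{H/2}|\nabla H|$. We have
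$$
\partial_k(v_1^2)=e^H\big((H_{ik}+H_iH_k)H_{\bar i}+H_iH_{\bar ik}\big),
$$
so $v_1\in W^{1,2}$ by Lemmas \ref{lem:mixed} and \ref{lem:pure}. Taking $g=v_1$ in \eqref{hardy} shows that $\nabla H\in L^4$. Hence
\begin{equation}\label{hess}
\nabla H\in L^4,\qquad \nabla^2H\in L^2 .
\end{equation}

\subsection{Proof of Proposition \ref{prop:grad}}
We use the weight of Chen and Cheng \cite{CC}. Let
$$
h=\Delta H,\qquad Q=e^{H/2}|\nabla H|^2,\qquad \mathcal E=e^{H/2}\big(|H_{ij}+\tfrac12H_iH_j|^2+|H_{i\bar j}|^2\big).
$$
Bochner's formula gives
$$
\Delta Q=\mathcal E+e^{H/2}\Big((R_{i\bar j}+H_{i\bar j})H_{\bar i}H_j+2\ip hH+\tfrac12h|\nabla H|^2\Big).
$$
Also $Q_k=e^{H/2}\big((H_{ik}+\frac12H_iH_k)H_{\bar i}+H_iH_{\bar ik}\big)$, so $|\nabla Q|^2\le2Q\mathcal E$. Hence $v=\sqrt{1+Q}$ satisfies
$$
\Delta v\ge\frac{e^{H/2}\ip hH}{v}-C(1+|h|)v .
$$
Put $B=1+|h|$. Multiply by a nonnegative $\zeta\in C_c^\infty(M)$ and integrate the term containing $\nabla h$ by parts. Using $|\nabla H|\le Cv$ and $v\ge1$, we get
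\begin{equation}\label{weak}
\int\ip v\zeta\le C\int\Big(B|\nabla\zeta|+\zeta B\frac{|\nabla v|}v+\zeta B^2v\Big).
\end{equation}
By \eqref{hess}, $v\in W^{1,2}\cap L^4$, and $B$ lies in every $L^p$. So \eqref{weak} extends to bounded $\zeta\in W^{1,2}$. By truncation it extends to $\zeta=v\,v_k^{b-1}$, where $v_k=\min(v,k)$ and $b\ge1$. For $y=v\,v_k^{(b-1)/2}$ this gives
$$
\int|\nabla y|^2\le Cb^2\int B^2y^2 .
$$
Fix $1<r<\min(q,2)$. Lemma \ref{lem:sobolev} and H\"older's inequality yield $\|y\|_{L^{2q}}\le Cb\|y\|_{L^{2r}}$. Letting $k\to\infty$,
$$
\|v\|_{L^{(b+1)q}}\le(Cb)^{2/(b+1)}\|v\|_{L^{(b+1)r}} .
$$
Iteration from $b=1$ shows that $v$ is bounded.\qed

\subsection{Conclusion}
Let $\xi$ be a smooth function on $X$, scaled so that $\ddc\xi\ge-\theta$. Then $|\Delta\xi|\le CT$. By \eqref{G} and Proposition \ref{prop:Lp}, each of the functions
$$
G,\qquad G+\xi,\qquad G-\ph
$$
satisfies \eqref{H} with $K=m+1$. Their gradients are therefore bounded. Taking differences bounds $|\nabla\xi|$ and $|\nabla\ph|$, and hence also $|\nabla F|$.

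Let $\xi$ run through the real and imaginary parts of the ambient coordinates, cut off in finitely many charts. This shows that $T$ is bounded, that is, $\theta\le C\om$. Finally,
$$
\Ric(\om)=\eta+m\theta-m\om-\ddc G
$$
lies in $L^2$ by Lemma \ref{lem:mixed}. This proves Theorem \ref{thm:main}.\qed

\section{Continuity of the distance function}

In this section we prove Theorem \ref{thm:distance}. The first lemma is a Moser--Trudinger type estimate for the complex Sobolev space of Dinh and Sibony; see Dinh--Marinescu--Vu \cite{DMV} for closely related inequalities. We include a proof of the form that we need. We write $B_r=B(0,r)\subset\C^n$ and $|\cdot|$ for Lebesgue measure.

\begin{lemma}\label{lem:tail}
Let $u\in W^{1,2}(B_5)$ be real and let $\Phi$ be psh on $B_5$, with $\ii\,\partial u\wedge\db u\le\ddc\Phi$. Suppose that $\sup_{B_5}\Phi$ exceeds the mean of $\Phi$ on $B_1$ by at most $e$. Let $\bar u$ be the mean of $u$ on $B_1$. Then, for $0<\rho<1/2$,
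$$
\Big|\Big\{z\in B_1:|u(z)-\bar u|>C\sqrt{e\log(1/\rho)}\Big\}\Big|\le C\rho ,
$$
where $C$ depends only on $n$.
\end{lemma}

\begin{proof}
Normalize $e=1$ and $\sup_{B_5}\Phi=0$. The mass of $\ddc\Phi$ on $B_4$ is bounded, and hence so is $\int_{B_4}|\nabla u|^2$. By the Poincar\'e and maximal inequalities there is a Lebesgue point $z_0\in B_1$ of $u$ such that $\Phi(z_0)\ge-C$, $|u(z_0)-\bar u|\le C$, and the maximal function of $|\nabla u|1_{B_4}$ at $z_0$ is at most $C$. The last property implies that the mean of $|u-u(z_0)|$ on $B(z_0,\rho)$ is at most $C\rho$.

Let $L$ be a complex line through $z_0$ and let $D_L=L\cap B(z_0,2)$. By Jensen's formula, $\ddc\Phi|_L$ has mass at most $C$ on $D_L$. So for almost every $L$, the restriction $u|_L$ has energy at most $C$ on $D_L$. The planar Trudinger inequality gives
\begin{equation}\label{trud}
\int_{D_L}e^{c|u-a_L|^2}\le C,
\end{equation}
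where $a_L$ is the mean of $u$ on $D_L$. By Jensen's inequality, the mean of $|u-a_L|$ on the annulus $\{\rho/2<|z-z_0|<\rho\}$ in $L$ is at most $C\sqrt{\log(1/\rho)}$.

The mean of $|u-u(z_0)|$ on this annulus is at most $1$, except for a set of lines of measure at most $C\rho$. For the remaining lines, $|a_L-\bar u|\le C\sqrt{\log(1/\rho)}$. On each of them, \eqref{trud} shows that $|u-\bar u|\le C\sqrt{\log(1/\rho)}$ outside a set of area $C\rho$. Integrating over $L$ proves the lemma.
\end{proof}

\noindent\textit{Proof of Theorem \ref{thm:distance}.}
Fix $y\in X$. By local parametrization there are a neighborhood $U$ of $y$ and a finite proper holomorphic map $\pi:U\to B_1$, of some degree $d$, with $\pi^{-1}(0)=\{y\}$. It is an unramified covering over the complement of a proper analytic set $Z$. Put $U_\delta=\pi^{-1}(B_\delta)$. Every component of $U_\delta$ maps onto $B_\delta$ and so contains $y$. Thus $U_\delta$ is connected, and by normality so is $U_\delta\cap M$. We claim that
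\begin{equation}\label{diam}
\operatorname{diam}_{d_\om}(U_\delta\cap M)\to0\qquad\text{as }\delta\to0 .
\end{equation}

We may assume that $\om$ has a bounded psh potential on $U$. Following \cite{GSS}, sum this potential over the fibers of $\pi$. The result extends across $Z$ to a bounded psh function $\Phi$ on $B_1$, with $\ddc\Phi=\pi_*\om$ off $Z$. The function $\Lambda(r)=\sup_{B_r}\Phi$ is bounded, increasing, and convex in $\log r$. Hence
\begin{equation}\label{slope}
e(\delta):=\Lambda(10\delta)-\Lambda(\delta)=o\big(1/\log(1/\delta)\big).
\end{equation}
Apply the submean inequality on the ball of radius $3\delta$ around a maximum point of $\Phi$ on $\overline B_\delta$. It shows that $\Lambda(10\delta)$ exceeds the mean of $\Phi$ on $B_{2\delta}$ by at most $Ce(\delta)$.

Let $u=d_\om(x_0,\cdot)$, where $x_0\in M$ is arbitrary. It is bounded by Lemma \ref{lem:sobolev}. For $z\notin Z$, list the values of $u$ on $\pi^{-1}(z)$ in increasing order:
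$$
u_1(z)\le\dots\le u_d(z).
$$
These functions are single valued and locally Lipschitz off $Z$, and they satisfy $\ii\,\partial u_j\wedge\db u_j\le C\ddc\Phi$ almost everywhere. Being bounded and of locally finite energy, they belong to $W^{1,2}_{\rm loc}(B_1)$. Let $a_j$ be the mean of $u_j$ on $B_{2\delta}$. For any fixed $N$, Lemma \ref{lem:tail} after rescaling, together with \eqref{slope}, gives
\begin{equation}\label{conc}
\max_j|u_j-a_j|\le\tau(\delta)\quad\text{on }B_{2\delta}\text{ outside a set of measure at most }C\delta^{N+2n}.
\end{equation}
Here $\tau(\delta)\to0$ as $\delta\to0$, uniformly in $x_0$.

Now let $x\in U_\delta\cap M$. Since $\om\ge c\theta$, the ball $\mathcal B=B_\om(x,c_1\delta)$ is contained in $U_{2\delta}$ for a fixed $c_1>0$. By \eqref{noncollapse}, its volume is at least a fixed power of $\delta$. On a log resolution, the klt condition shows that the density of $\pi_*\Omega$ is in $L^p_{\rm loc}$ for some $p>1$. Since $F$ is bounded, H\"older's inequality then gives $|\pi(\mathcal B)|\ge\delta^N$ for small $\delta$, with $N$ independent of $x$ and $\delta$.

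Use this $N$ in \eqref{conc}. For small $\delta$, some point of $\mathcal B$ projects outside $Z$ and outside the exceptional set. Therefore
$$
\min_j|u(x)-a_j|\le c_1\delta+\tau(\delta).
$$
So $u$ maps the connected set $U_\delta\cap M$ into a union of $d$ short intervals. Its oscillation there is at most $2d\,(c_1\delta+\tau(\delta))$. Taking $x_0\in U_\delta\cap M$ proves \eqref{diam}.

By \eqref{diam}, the identity of $M$ extends to a continuous map from $X$ to the completion. The image is compact and dense, so the map is surjective. Since $\om\ge c\theta$, every smooth function on $X$ is Lipschitz for $d_\om$. Such functions separate points, so the map is injective. It is therefore a homeomorphism.\qed

\section{Applications}

\noindent\textit{Proof of Theorem \ref{thm:csck}.}
Theorem \ref{thm:main} gives $\om\ge c\theta$, and Theorem \ref{thm:distance} then identifies the completion with $X$.\qed

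\medskip
The same conclusion holds for every $\om\in\cK$ with bounded scalar curvature. This includes singular K\"ahler--Einstein metrics on klt spaces, and extremal metrics in $\cK$ whose scalar curvature is bounded.

When the potential is H\"older continuous, the identification is quantitative. By \cite[Proposition 1]{GSS}, if $\ph$ is $C^\alpha$ in local embeddings, then $d_\om\le Cd_\theta^{\alpha/(2D)}$ on $M$, where $D$ depends only on $(X,\theta)$. Theorem \ref{thm:main} supplies the matching lower bound.

\begin{corollary}
Let $\om\in\cK$ have bounded scalar curvature, and suppose that $\ph\in C^\alpha(X)$ with $0<\alpha\le1$. Then there is $C>0$ such that
$$
C^{-1}d_\theta(x,y)\le d_\om(x,y)\le C\,d_\theta(x,y)^{\alpha/(2D)},\qquad x,y\in X .
$$
\end{corollary}

\end{document}
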